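\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Af}{\mathbb{A}^\infty}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\pg}{\mathrm{pg}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Gsc}{G^{\mathrm{sc}}}
\newcommand{\Smin}{S^{\mathrm{min}}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
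\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Fr}{Fr}

\title{Motives and $p$-adic cohomology of\\ potentially good reduction loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a Shimura variety over a $p$-adic field has the same Berkovich motive as its potentially good reduction locus, for every Shimura datum, every $p$ and every neat level. Hence the two have the same $\ell$-adic, overconvergent de Rham and Hyodo--Kato cohomology. For \'etale cohomology with $p$-torsion automorphic coefficients, we prove that restriction to the locus is bijective below the codimension $c$ of the minimal boundary and injective in degree $c$. Neither range can be enlarged in general.
\end{abstract}

\section{Introduction}
Consider a Shimura variety $\Sh_K(G,X)$ of neat level, and a place $v$ of its reflex field $E$ dividing a prime $p$. Write $S=S_K$ for the analytic space attached to $\Sh_K(G,X)_{E_v}$. When $S$ classifies abelian varieties, those with potentially good reduction form a quasi-compact open subset $S^\pg$. This is the part of $S$ seen by integral models, and one wants to know how much cohomology is lost in passing to it.

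Imai and Mieda \cite{IM} defined $S^\pg$ without a moduli problem. A classical point of $S$ gives, for each prime $\ell$, a Galois representation on $\fg_{\Q_\ell}$, where $\fg=\Lie G^\ad$. Call the point \emph{$\ell$-good} if this representation is potentially unramified ($\ell\ne p$) or potentially crystalline ($\ell=p$). For data of preabelian type, they proved that the good points are the classical points of a quasi-compact open subset $S^\pg$. Their main theorem concerns the map
\begin{equation}\label{eq:IM}
 H^i_c(S^\pg_{\Cp},\cL)\to H^i_c(S_{\Cp},\cL)
\end{equation}
for an automorphic $\ell$-adic sheaf $\cL$ with $\ell\neq p$. Under a condition on the center of $G$, it says that the kernel and cokernel have no supercuspidal subquotient in the limit over $K$. Lan and Stroh \cite{LS} showed that \eqref{eq:IM} is bijective when good integral toroidal compactifications exist, and Wu \cite{Wu} extended this to all data of abelian type. For the remaining types, integral models at large primes are studied in \cite{BST,MY}.

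These comparison theorems exclude $p$-adic coefficients. Our aim is to include them, and to do so for all Shimura data. We first need the locus in this generality.

\begin{thm}[Theorem \ref{thm:geom}]\label{thm:A}
For any $(G,X)$, being $\ell$-good is independent of $\ell$, and the good points are the classical points of a unique quasi-compact open subset $S^\pg$ of the adic space $S$.
\end{thm}

The first main result compares $S$ with $S^\pg$ before any realization is taken.

\begin{thm}[Theorem \ref{thm:motive}, Corollary \ref{cor:real}]\label{thm:B}
Let $\cH$ be an overconvergent, disc-invariant \'etale sheaf of complexes on smooth rigid spaces over $E_v$. Then $\cH(S)\to\cH(S^\pg)$ is an isomorphism. In particular $S^\pg$ and $S$ have the same Berkovich motive, the map \eqref{eq:IM} is bijective, and
\[
 H^i_{\mathrm{dR}}(\Sh_K(G,X)_{E_v})\cong H^i_{\mathrm{dR}}(S^{\pg,\dagger}),\qquad
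 H^i_{\mathrm{HK}}(S_{\Cp})\cong H^i_{\mathrm{HK}}(S^{\pg,\dagger}_{\Cp})
\]
for all $i$, where $\dagger$ denotes the overconvergent structure.
\end{thm}

\'Etale cohomology with $p$-torsion coefficients is not disc-invariant, and for it the comparison in all degrees is false. The second main result is what remains true. Call a finite local system on $S_{\Cp}$ \emph{automorphic} if it becomes constant at some deeper level.

\begin{thm}[Theorem \ref{thm:modp}, Section \ref{sec:ex}]\label{thm:C}
Let $c$ be the codimension of the boundary in the minimal compactification of $S$, and $\cL$ an automorphic local system of finite abelian $p$-groups. Then
\[
 H^i(S_{\Cp},\cL)\to H^i(S^\pg_{\Cp},\cL)
\]
is bijective for $i<c$ and injective for $i=c$. For every $c\geq1$ there is an example with infinite cokernel in degree $c$. There is also an example with non-zero kernel in degree $c+1$.
\end{thm}

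This is a $p$-adic \'etale counterpart of Lan's higher Koecher principle for coherent cohomology \cite{Lan}, and like that principle it is proved through Fourier--Jacobi expansions. The ranges are optimal as general statements. We do not determine the best range for each individual datum.

All three theorems rest on a uniformization of $S\setminus S^\pg$ by the mixed Shimura varieties at the boundary. For moduli of abelian varieties this is the theory of Tate, Raynaud and Mumford (see \cite{FC,Ma}). We construct it from Hecke correspondences, with no integral model of $S$. The boundary attracts nearby points under suitable Hecke operators, and $S^\pg$ turns out to be the set of points with bounded Hecke orbit. The construction imitates that of B\"ottcher coordinates in dynamics, and uses Tate's limit for canonical metrics. Comparing motives by shrinking annuli is a standard device; see \cite{AIS}.

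The paper is arranged as follows. Sections \ref{sec:Gal} and \ref{sec:rig} contain lemmas on Galois representations and on rigid spaces. Section \ref{sec:Sh} recalls the structure of the boundary. In Section \ref{sec:unif} we construct the uniformization and the locus $S^\pg$. The comparison theorems are proved in Section \ref{sec:coh}, and Section \ref{sec:ex} gives the examples.

\bigbreak
\noindent{\bfseries Notation}\quad
We fix a prime $r\ne p$. The letter $F$ denotes a finite extension of $\Q_p$, with $\ord(p)=1$ and $|\cdot|=p^{-\ord}$. Rigid spaces are separated and taut, and are also regarded as Berkovich spaces \cite[\S8.3]{Hu1}. From now on, topological terms refer to the Berkovich topology. A \emph{domain} is a strictly analytic domain, so compact domains are the quasi-compact open subsets of the adic space. The words ``smooth'' and ``\'etale'' have their adic meaning. A variety and its analytification are denoted by the same letter. Complexes are objects of the derived $\infty$-category of abelian groups.

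\section{Degeneration of Galois representations}\label{sec:Gal}
An $\ell$-adic representation of $\Gal(\overline F/F)$ is \emph{good} if it is potentially unramified ($\ell\neq p$) or potentially crystalline ($\ell=p$). For $\ell=r$ we normalize the monodromy operator $N$ by the Kummer character of $p$ and a fixed basis of $\Z_r(1)$. It is then unchanged by finite extension of $F$.

\begin{lem}\label{lem:ss}
Let $\Gal(\overline F/F)$ act continuously and semisimply on a semisimple Lie algebra over $\Q_\ell$. If $\ell=p$, assume that the action is de Rham with Hodge--Tate weights in $\{-1,0,1\}$. Then it is good.
\end{lem}

\begin{proof}
If $\ell\ne p$, the kernel of $N$ has a stable complement. There $N$ is injective and nilpotent, so the complement is zero.

If $\ell=p$, we may assume that the representation is semistable. Its filtered $(\varphi,N)$-module $D$ is a semisimple Lie algebra and $N$ is a derivation. Thus $N=\operatorname{ad}n$, with $n$ nilpotent and $\varphi(n)=p^{-1}n$. Suppose $n\neq0$. The line spanned by $n$ is a subobject with $t_N=-1$ and $t_H\geq-1$. Hence it is weakly admissible and comes from a subrepresentation. It therefore has an $N$-stable complement, which contains $N(D)$. But $n\in[n,D]$ by the Jacobson--Morozov theorem, a contradiction.
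\end{proof}

Let $H$ be a linear algebraic group over $\Q_\ell$ with a representation $V$. Let $(X_J)$ be a tower of smooth $F$-varieties with an action of $H(\Q_\ell)$, indexed by small compact open subgroups $J$, such that $X_\infty\to X_J$ is a $J$-torsor. If $\ell=p$, assume that the local system attached to $V$ is de Rham. A point $x\in X_\infty(\overline F)$ gives a homomorphism $\rho_x$ from an open subgroup of $\Gal(\overline F/F)$ to $J$.

\begin{lem}\label{lem:deg}
Assume that $xH(\Q_\ell)$ has relatively compact image in $X_J$. Let $\mu$ be a cocharacter of $H$ and put $g=\mu(\ell)$. If $\rho_0=\lim_{j\to\infty}g^{-j}\rho_xg^j$ exists and is good on $V$, then $\rho_x$ is good on $V$.
\end{lem}

\begin{proof}
After a finite extension of $F$, all the $g^{-j}\rho_xg^j$ with $j\ge0$ map $\Gal(\overline F/F)$ into $J$. Then the images $x_j\in X_J$ of $xg^j$ are $F$-rational, so a subsequence converges to some $z\in X_J(F)$. By Krasner's lemma, $\rho_z$ is conjugate to $\rho_0$ in every finite quotient of $J$, hence in $J$. So $z$ is good. All points of $X_J(F)$ near $z$ are then good. For $\ell\ne p$ this is Kisin's local constancy theorem \cite{Kis}, and for $\ell=p$ it is \cite[Theorem 1.1]{Shi}. Thus some $x_j$ is good, and its representation on $V$ is isomorphic to that of $x$.
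\end{proof}

\section{Cohomology theories and torus torsors}\label{sec:rig}
\begin{defn}
A \emph{motivic theory} is an \'etale sheaf of complexes $\cH$ on smooth rigid spaces over $F$ with the following properties.
\begin{enumerate}
\item (Disc invariance) $\cH(X)\cong\cH(X\times\mathbb B^1)$, where $\mathbb B^1$ is the closed unit disc.
\item (Overconvergence) For a compact domain $V\subset X$ we have $\cH(V)=\varinjlim\cH(V')$, where $V'$ runs through the compact domains that are neighborhoods of $V$ in $X$.
\end{enumerate}
\end{defn}

One example is $R\Gamma((-)_{\Cp},\Z/\ell^n)$ with $\ell\neq p$. Another is overconvergent de Rham cohomology. It is a disc-invariant \'etale sheaf on smooth rigid spaces by \cite{Ve}, and (ii) reduces to rational subdomains of dagger affinoids, where it holds for the de Rham complexes themselves. Finally, the objects of Scholze's category $\mathcal D^{\mathrm{eff}}_{\mathrm{mot}}(F)$ of Berkovich motives \cite{Sc2} are disc-invariant finitary arc-sheaves, so each defines a motivic theory. Hence a morphism that is an isomorphism for all motivic theories is an isomorphism of Berkovich motives.

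Let $T$ be a split torus with cocharacter group $\Lambda$, and $M\to A$ a $T$-torsor over a smooth rigid space. A continuous map $\val\colon M\to\Lambda_\R$ is \emph{equivariant} if $\val(ty)=\ord(t)+\val(y)$ for points over all complete extensions of $F$. It is \emph{locally trivial} if moreover $M$ has, \'etale locally on $A$, a section on which $\val=0$.

\begin{lem}\label{lem:convex}
Let $\cH$ be a disc-invariant \'etale sheaf of complexes, and assume that $\val$ is locally trivial. Then $\cH(M)\cong\cH(\val^{-1}O)$ for every contractible open subset $O\subset\Lambda_\R$.
\end{lem}

\begin{proof}
We may assume $M=A\times T$ and $\val=\ord$. For rational $a\leq b$, the disc $\{\ord z\geq a\}$ is the union of the disc $\{\ord z\geq b\}$ and the annulus $\{a\leq\ord z\leq b\}$. Both discs become unit discs over a finite extension. By the Mayer--Vietoris sequence, restriction from the annulus to $\{\ord z=b\}$ is an isomorphism on $\cH$, also after taking the product with any smooth space. By inversion the same holds for $\{\ord z=a\}$, and then for every inclusion of annuli.

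It follows that $\cH(M)\cong\cH(\val^{-1}O)$ for every non-empty open box $O$. Hence $O\mapsto\cH(\val^{-1}O)$ is the constant sheaf on $\Lambda_\R$ with value $\cH(M)$.
\end{proof}

\begin{lem}\label{lem:oc}
Let $D$ be a strict normal crossings divisor in a smooth proper $F$-variety $X$, and $V\subset X$ a compact domain. Let $\cH$ be a motivic theory or $R\Gamma((-)_{\Cp},\F_p)$. Then $\cH(V\setminus D)=\varinjlim\cH(V'\setminus D)$, with $V'$ as above.
\end{lem}

\begin{proof}
For $\F_p$, let $j\colon X\setminus D\to X$ be the inclusion. The sheaves $R^ij_*\F_p$ are analytifications of constructible sheaves \cite[Theorem 3.8.1]{Hu1}. So they are overconvergent, which gives the claim.

For a motivic theory, the Mayer--Vietoris sequence lets us replace $X$ by an affinoid with \'etale coordinates $z_i$, such that $D=\{z_1\cdots z_k=0\}$ and $V$ is a rational domain. For small $\varepsilon$, the set $\{|z_1|\leq\varepsilon\}$ is the product of $\{z_1=0\}$ and a disc, compatibly with the coordinates \cite[Theorem 1.18]{Kie}. After shrinking $\varepsilon$, it meets $V$, and each $V'$ obtained by slightly relaxing the inequalities defining $V$, in such a product. By the preceding proof, removing $\{|z_1|<\varepsilon\}$ changes neither side. We conclude by induction on $k$.
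\end{proof}

\section{Shimura varieties and their boundaries}\label{sec:Sh}
\subsection{A reduction}\label{subsec:red}
Let $\Gsc$ be the simply connected cover of $G^\ad$, and $T_0\subset G^\ad$ a maximal $\Q$-torus through which a special point of $X$ factors. That point defines a Shimura datum on $G_1=\Gsc\rtimes T_0$. It has adjoint group $G^\ad$ and trivial weight, and its center is compact over $\R$.

Over $\overline\Q$, every connected component of $\Sh_K(G,X)$ has a finite Galois cover by a component of a Shimura variety for $G_1$, compatibly with the maps to the adjoint Shimura variety and a Hecke translation there. Goodness is read off on the adjoint variety. Compact domains are preserved by finite \'etale images and inverse images. The comparison statements of Theorems \ref{thm:B} and \ref{thm:C} descend along finite Galois covers.

We may therefore assume, until Section \ref{sec:ex}, that \emph{the weight is trivial and $Z(G)(\R)$ is compact}. We may also shrink $K$ and work over a finite extension $F$ of $E_v$. The limit $S_\infty$ of the tower is now a $K$-torsor over $S$. Put $d=\dim S$.

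The local system $\fg_{\Q_p}$ is de Rham by \cite[Theorem 1.2]{LZ}. Its Hodge--Tate weights are constant on connected components, and at special points they lie in $\{-1,0,1\}$.

\subsection{Boundary charts}
We recall the following facts from \cite[Chapters II, III]{AMRT} and \cite[Chapters 3, 4, 6--9, 12]{Pi1}; see also \cite[\S3]{Pi2} and \cite[\S8]{BW}. A \emph{cusp} $\Phi=(P,X^+,a)$ consists of a proper admissible parabolic $\Q$-subgroup, a component of $X$, and an element $a\in G(\Af)$. There are finitely many cusps up to equivalence at level $K$. Replacing $K$ by $aKa^{-1}$ turns $a$ into $1$, so we describe only that case.

\smallskip
(a) The group $P$ has normal subgroups $U\subset W\subset Q$, where $W$ is its unipotent radical. There is a cocharacter $\lambda$ of $Q$, central modulo $W$, whose weights on $\fg$ lie in $[-2,2]$. The groups $U$, $W$, $P$ correspond to the weights $-2$, $<0$, $\leq0$. The group $Q$ acts on the vector group $U$ by a scalar character $\chi$. There is a self-adjoint homogeneous open cone $C\subset U(\R)$, and the monodromy filtration on $\fg$ of any element of $C$ is the filtration split by $\lambda$.

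\smallskip
(b) The mixed Shimura variety $M$ of level $K\cap Q(\Af)$ has fibrations $M\to A\to B$. Here $B$ is a pure Shimura variety for $Q/W$. The map $A\to B$ is a torsor under an abelian scheme whose rational Tate modules are the local systems attached to $W/U$. The map $M\to A$ is a torsor under a split torus $T$, whose cocharacter group is a lattice $\Lambda\subset U(\Q)$. Write $\mathcal O_M=\bigoplus_{\beta\in\Lambda^\vee}L_\beta$. If $\beta$ is \emph{positive}, meaning $\beta>0$ on $\overline C\setminus\{0\}$, then $L_\beta$ is ample over $B$. Translation by $q\in Q(\Af)$ is equivariant for the isogeny of tori given by the rational number $|\chi(q)|$. The group $K\cap U(\Af)$ acts on the tower $M_\infty$ as the Tate module of $T$, through a basis of $\widehat\Z(1)$ depending on the component.

\smallskip
(c) A torsion-free arithmetic group $\Delta$ of automorphisms of $(\Lambda,C)$ acts on $M$, and acts on $B$ through a finite quotient. The varieties $\Delta\backslash B$ are the boundary strata of the minimal compactification $\Smin$. Let $C^*$ be the convex hull of the rational rays in $\overline C$. A rational $\beta$ is positive as soon as $\beta>0$ on $C^*\setminus\{0\}$.

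\smallskip
(d) Let $\pi\colon S^\Sigma\to\Smin$ be a smooth projective toroidal compactification with strict normal crossings boundary. At $\Phi$ it is given by a $\Delta$-stable fan with support $C^*$ and finitely many orbits. Every rational polyhedral cone in $C^*$ is covered by finitely many cones of the fan. The group $\Delta$ permutes freely the \emph{interior} cones, those meeting $C$. Let $\overline M$ be the relative torus embedding defined by the fan, and $\partial M$ the union of the strata of the interior cones. There is an isomorphism $\hat u$, defined over $E$, from the completion of $\overline M$ along $\partial M$, divided by $\Delta$, to the completion of $S^\Sigma$ along $\pi^{-1}(\Delta\backslash B)$. As $K$ varies, the stacks $\coprod_\Phi[\Delta\backslash M]$ form a tower with an action of $G(\Af)$ and Galois group $K$ over level $K$, and $\hat u$ is equivariant.

\smallskip
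Fix a faithful representation of $G$ with a lattice graded by $\lambda$. Call $K$ \emph{standard} if it is a neat principal congruence subgroup of level divisible by $r$. For such $K$ and an integer $n\geq1$, put $K(n)=K\cap\lambda(n)K\lambda(n)^{-1}$. It meets $P(\Af)$ in the same group as $K$ does, so it has the same $M$ and $\Delta$. Let
\[
 p_1,p_2\colon S_{K(n)}\to S_K
\]
be the projection and the translation by $\lambda(n)$. Under $\hat u$ they correspond to the identity and to an endomorphism $\varphi_n$ of $M$ commuting with $\Delta$. The centralizer of $\lambda$ gives a section $B\to M$ fixed by $\varphi_n$. With this origin, $\varphi_n$ is the identity on $B$ and multiplication by $n$ on $A$, and $\varphi_n(ty)=t^{n^2}\varphi_n(y)$.

\subsection{Height functions}
\begin{lem}
There is a unique equivariant map $\val\colon M\to U(\R)$, compatible with change of level, such that $\val(yq)=|\chi(q)|\val(y)$ for $y\in M_\infty$ and $q\in Q(\Af)$.
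\end{lem}

\begin{proof}
Choose an equivariant $\val_0$ at some level, using continuous metrics on the $L_\beta$. For fixed $q$, the function $\val_0(yq)-|\chi(q)|\val_0(y)$ comes from $A$ at a finite level, so it is bounded over compact subsets of $B$. The element $g=\lambda(r)\in Q(\Q_r)$ acts on $B$ with finite order. Hence $\val(y)=\lim_jr^{-2j}\val_0(yg^j)$ converges locally uniformly and is independent of $\val_0$. Any conjugate $g'$ of $g$ in $Q(\Af)$ gives the same limit, because $g^{-j}g'^j$ stays in a compact subset of $W(\Q_r)$. This gives the transformation law. Uniqueness follows from the limit formula.
\end{proof}

By uniqueness, $\val$ commutes with $\Delta$. For $w\in C^*$ put
\[
 h(w)=\min\{\beta(w)\mid 0\neq\beta\in\Lambda^\vee,\ \beta\geq0\text{ on }C\}.
\]
This function is concave, homogeneous and $\Delta$-invariant. It is positive exactly on $C$, and $h\geq1$ on $C\cap\Lambda$. A change of lattice multiplies it by a function bounded above and below. On a cone $\sigma$ of the fan, finitely many $\beta$ suffice in the minimum, by Dickson's lemma. So for $t>0$ the set $\sigma_{\geq t}=\{w\in\sigma\mid h(w)\geq t\}$ is a polyhedron contained in $C$. Given $w_0\in C$, there is thus $\varepsilon>0$ with
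\begin{equation}\label{eq:core}
 \sigma_{\geq t}\subset\varepsilon tw_0+C\qquad(t>0).
\end{equation}

For a polyhedron $\Pi\subset\sigma$, let $M_\Pi$ be the closure of $\val^{-1}(\Pi)$ in $\overline M$. The function $h\circ\val$, again written $h$, extends continuously to each $M_\sigma$, with the value $\infty$ exactly on $\partial M$. For $t\geq0$ and $B_0\subset B$, let $\overline M(B_0,t)$ be the part of $\bigcup_\sigma M_\sigma$ over $B_0$ where $h>t$. The set $\overline M(B,t)$ is an open neighborhood of $\partial M$ on which $\Delta$ acts freely and properly. For $t>0$, the set $\{h\geq t\}$ is compact modulo $\Delta$ over compact subsets of $B$.

\section{Uniformization of the bad reduction locus}\label{sec:unif}
We prove the next theorem by induction on $d$. By Section \ref{subsec:red}, parts (i) and (ii) then hold for all data, so we may use them for each $B$. Put
\[
 \Omega=\{y\in M|_{B^\pg}\mid\val(y)\in C\},\qquad Y_\Phi=\Delta\backslash\Omega.
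\]

\begin{thm}\label{thm:geom}
\begin{enumerate}
\item There is a compact domain $S^\pg\subset S$ whose classical points are, for every $\ell$, exactly the $\ell$-good ones.
\item No point of $S\setminus S^\pg$ has relatively compact $\Gsc(\Q_r)$-orbit in $S$.
\item There are open subsets $\varnothing=O_{-1}\subset O_0\subset\dots\subset O_{d-1}=\Smin\setminus S^\pg$ such that $Z_m=O_m\setminus O_{m-1}$ is a domain and
\[
 Z_m\cap S\cong\coprod_{\dim B=m}Y_\Phi .
\]
A subset of $Y_\Phi$ is relatively compact in $Z_m$ if and only if $h$ has a positive lower bound on it.
\end{enumerate}
\end{thm}

A compact domain is the closure of its classical points, so $S^\pg$ is unique and Hecke stable.

\subsection{Convergence near the boundary}
\begin{prop}\label{prop:conv}
Let $B_0\subset B$ be open, relatively compact and $\Delta$-stable. For large $t$, the map $\hat u$ is the completion of an isomorphism $u$ from $\Delta\backslash\overline M(B_0,t)$ onto an open subset of $S^\Sigma$, matching the boundaries.
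\end{prop}

\begin{proof}
A function $f$ on an affine open subset of $\Smin$ has an expansion $\hat u^*f=\sum_\beta f_\beta$, where $\beta\geq0$ on $C$ and $f_\beta$ is a section of $L_\beta$. Let $B_1$ be a compact subset of $B$ lying over this affine open, and $M^0$ the compact set $\{\val=0\}$ over $B_1$. Fix a primitive $w_0\in C\cap\Lambda$. We claim that there is $R_1$ with
\begin{equation}\label{eq:FJ}
 |f_\beta|\leq R_1^{1+\beta(w_0)}\quad\text{on }M^0.
\end{equation}
To prove this we may assume that $K$ is standard, and that the ray through $w_0$ belongs to the fans at the levels $K$ and $K(2)$. Along its stratum $p_1$ is \'etale, and $\psi=p_2p_1^{-1}$ corresponds to $\varphi=\varphi_2$.

Let $y$ be a point of $M^0$ over a complete field $k$, and $\gamma_y\in S^\Sigma(k[[z]])$ the image under $\hat u$ of the arc $w_0(z)y$. Then
\[
 \psi(\gamma_y(z))=\gamma_{\varphi y}(z^4).
\]
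Cover the compact set of points $\gamma_y(0)$ by finitely many compact sets, each inside an algebraic \'etale chart whose first coordinate defines the boundary. In such coordinates, centered at $\gamma_y(0)$ and $\gamma_{\varphi y}(0)$, write
\[
 \gamma_y=(z(\alpha_y+\xi_1),\xi_2,\dots,\xi_d),\qquad \psi=(x_1^4\psi_1,\psi_2,\dots,\psi_d),
\]
with $\alpha_y\in k^\times$ and $\xi_y=(\xi_i)\in(zk[[z]])^d$. Here $\psi_1(0)\neq0$, and $(\partial\psi_i/\partial x_j)_{i,j\geq2}$ is invertible at $0$ because $\varphi$ is \'etale on the stratum. Divide the first equation by $z^4$. The resulting system has invertible Jacobian in $\xi_y$ at the origin, so it can be solved as
\[
 \xi_y(z)=\Theta_y\bigl(z,\xi_{\varphi y}(z^4)\bigr),\qquad\Theta_y(0,0)=0.
\]
The series $\Theta_y$ comes from finitely many algebraic data by the implicit function theorem. Since $M^0$ is compact, there is $R\geq1$, independent of $y$, such that its coefficients of degree $j$ are bounded by $R^j$.

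We show by induction on $m$, for all $y$ at once, that the coefficient of $z^m$ in $\xi_y$ is bounded by $R^m$. Note that $\varphi M^0\subset M^0$. A monomial of $\Theta_y$ of bidegree $(i,j)$ contributes through coefficients of $\xi_{\varphi y}$ of degrees $m_1,\dots,m_j\geq1$ with $m=i+4\sum m_\nu$. Its contribution is at most $R^{i+j+\sum m_\nu}\leq R^m$, as required.

Hence the coefficient of $z^m$ in $f(\gamma_y(z))$, which is $\sum_{\beta(w_0)=m}f_\beta(y)$, is bounded by $R_1^{1+m}$ for some $R_1$. As $M^0$ is stable under the unit torus, Cauchy's inequality gives \eqref{eq:FJ}.

By \eqref{eq:core} and \eqref{eq:FJ}, the expansions converge where $h$ is large. They define a $\Delta$-invariant map to $\Smin$ over a neighborhood of the closure of $B_0$. The morphism $\pi$ is the blow-up of an ideal, whose pull-back is invertible formally along $\partial M$, hence near $\partial M$. So the map lifts to $S^\Sigma$ for large $t$. The lift has completion $\hat u$. It is therefore a local isomorphism matching the boundaries at each point of $\Delta\backslash\partial M$, and is injective on that set. Compactness gives the proposition.
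\end{proof}

\subsection{Analytic continuation}
\begin{lem}\label{lem:triv}
Over $B^\pg$, the geometric fibers of $A$ have good reduction and $\val$ is locally trivial.
\end{lem}

\begin{proof}
We may assume that $K$ is standard. At a classical point of $B^\pg$, the $r$-adic monodromy operator is a nilpotent element of $\Lie(Q/W)$ with zero adjoint image. So it vanishes, and $A$ has potentially good reduction there by the N\'eron--Ogg--Shafarevich criterion.

Let $\beta$ be positive. As $[2]^*L_\beta\cong L_\beta^4$, the rigidified bundle $L_\beta$ is symmetric, and $L_\beta^2$ is pulled back from the Poincar\'e bundle by a polarization. After a finite \'etale cover, $B^\pg$ thus maps to the good reduction locus of a fine moduli space of polarized abelian varieties. Hence $(A,L_\beta^2)$ extends to a formal abelian scheme with a symmetric rigidified line bundle. The resulting metric is compatible with $\varphi_2$, so it is the metric defined by $\val$. Consequently $2\beta\circ\val$ is, locally on $A$, the order of an invertible function of weight $2\beta$. The positive $\beta$ span $\Lambda^\vee_\Q$, and extracting roots of these functions gives the required sections.
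\end{proof}

Write $e(y)$ for the absolute ramification index of a classical point $y$. Since $A|_{B^\pg}$ is compact, the lemma gives an integer $n_0\ge1$ such that
\begin{equation}\label{eq:den}
 n_0e(y)\val(y)\in\Lambda\quad\text{for all classical }y\in M|_{B^\pg}.
\end{equation}

\begin{prop}
The maps $u$ extend uniquely to a Hecke equivariant system of \'etale morphisms $u\colon\coprod_\Phi Y_\Phi\to S$.
\end{prop}

\begin{proof}
Put $\Omega_t=\Omega\cap\{h>t\}$ for $t\geq0$. Since $h$ is concave, Lemma \ref{lem:convex} shows that each inclusion $\Omega_{t'}\subset\Omega_t$ is an isomorphism on $H^0$ and $H^1$ with coefficients in $\Z/r$. So it is bijective on components and surjective on pro-$r$ fundamental groups. By the identity theorem, extensions of $u$ are unique, inherit the equivariance of $\hat u$, and descend along change of level. We may thus assume that $K$ is standard.

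Suppose that $u$ is defined on $\Omega_t$. Let $n$ be a large power of $r$ such that the components of $\lambda(n)$ outside $r$ lie in $K$. Then the monodromy groups of $p_2\colon S_{K(n)}\to S_K$ are $r$-groups. The \'etale map $u\varphi_n$ is defined on $\Omega_{t/n^2}$. On $\Omega_{t'}$ with $t'$ large, it is lifted through $p_2$ by the map $u$ of level $K(n)$. This lift extends to $\Omega_{t/n^2}$, and its composite with $p_1$ extends $u$.
\end{proof}

\begin{lem}\label{lem:bad}
For a classical point $y\in\Omega$, the point $u(y)$ is $\ell$-good for no $\ell$. For any lift of $y$ to $M_\infty$, its $r$-adic monodromy operator lies in $\Z_r^\times\val(y)\subset\fg_{\Q_r}$.
\end{lem}

\begin{proof}
By equivariance, $y$ and $u(y)$ have the same Galois representations. The set $\Omega$ is non-empty and Hecke stable, so it meets every component of $M$. Hence $\fg_{\Q_p}$ is de Rham on $M$, by the rigidity theorem of \cite{LZ}. By \eqref{eq:den}, over a finite extension we can write $y=ty_0$ with $t\in T$ and $\val(y_0)=0$.

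The $Q(\Q_\ell)$-orbit of $y_0$ lies in the compact set $\{\val=0\}$ over $B^\pg$. The limit of $\rho_{y_0}$ under $\lambda$ is its Levi component, which is the representation attached to the image of $y_0$ in $B^\pg$. This limit is de Rham on $\fg$ if $\ell=p$, and its monodromy operator vanishes as in Lemma \ref{lem:triv}. By Lemma \ref{lem:deg}, $\rho_{y_0}$ is good on $\fg$.

By (b) we have $\rho_y=\kappa_t\rho_{y_0}$, where $\kappa_t$ is the Kummer cocycle of $t$, with values in $U(\Q_\ell)$. This gives the formula for the monodromy operator. The extension defined by $\kappa_t$ lies in the Tannakian category generated by the representations $\rho_y$ and $\rho_{y_0}$ on $\fg$. It is not good, since $\ord(t)=\val(y)\neq0$. So $\rho_y$ is not good.
\end{proof}

\begin{prop}\label{prop:inj}
The morphism $u\colon\coprod_\Phi Y_\Phi\to S$ is injective.
\end{prop}

\begin{proof}
Since $u$ is \'etale and separated, it suffices to consider $\overline F$-points. Both towers are $K$-torsors, so it suffices to show that two points $z,z'$ at infinite level with the same image $x$ are equal.

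Choose a cocharacter $\mu$ of $G^{\mathrm{der}}_{\Q_r}$ splitting the monodromy filtration of $x$ on $\fg_{\Q_r}$, and put $g=\mu(r)$. Write $z=ya$ with $y\in M_\infty$ and $a\in G(\Af)$. By Lemma \ref{lem:bad} and (a), such a $\mu$ exists, and $a_r\mu a_r^{-1}$ is $W(\Q_r)$-conjugate to $\lambda$. Hence $zg^j=yq^ja$, where $q\in Q(\Q_r)$ and $|\chi(q)|=r^2$. Thus $h(zg^j)\to\infty$, and likewise $h(z'g^j)\to\infty$.

Inequivalent cusps give disjoint compact subsets $\Delta\backslash B^\pg$ of $\Smin$. So by Proposition \ref{prop:conv}, $u$ is injective at level $K$ where $h$ is large. For large $j$ we get $z'g^j=zg^jk$ with $k\in K$. This $k$ fixes $xg^j$, so $k=1$.
\end{proof}

\subsection{The partition}
For $m<d$, let $O_m$ be the set of points of $\Smin$ whose Hecke orbit has closure meeting a stratum of dimension at most $m$. Put $Z_m=O_m\setminus O_{m-1}$ and $V=\Smin\setminus O_{d-1}$.

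\begin{prop}\label{prop:part}
Parts (ii) and (iii) of Theorem \ref{thm:geom} hold with $V$ in place of $S^\pg$.
\end{prop}

\begin{proof}
Take a cusp with $\dim B=m$, a standard level, and $B_0\supset B^\pg$. Choose $t$ so that Proposition \ref{prop:conv} applies at the levels $K$ and $K(2)$. As $\pi$ is proper, $\Delta\backslash B_0$ has an open neighborhood $\mathcal N\subset\Smin$ with $\pi^{-1}\mathcal N\subset u(\overline M(B_0,t))$. Since $\pi_*\mathcal O=\mathcal O$, the projection to $B$ descends to a morphism $b\colon\mathcal N\to\Delta\backslash B$.

If $x=\pi u(y)\in\mathcal N$, the points $\pi u(\varphi_2^jy)$ are Hecke translates of $x$ and converge to $b(x)$. Hence $\mathcal N\subset O_m$. It follows that $O_m$ is the union of the Hecke translates of the sets $\mathcal N$ with $\dim B\leq m$, so it is open.

If $b(x)\notin\Delta\backslash B^\pg$, then by induction the orbit of $b(x)$ accumulates at a smaller stratum, so $x\in O_{m-1}$. By equivariance, $Z_m\cap S$ is therefore contained in the union of the $u(Y_\Phi)$ with $\dim B=m$. Conversely, a power of $\lambda(r)$ moves any point of such a $u(Y_\Phi)$ into $\mathcal N$. So the point lies in $O_m$. By Proposition \ref{prop:inj} it lies in no $Z_{m'}$ with $m'<m$. Thus $Z_m\cap S=\coprod u(Y_\Phi)$. This also proves (ii), because a power of $\lambda(r)$ lifts to $\Gsc(\Q_r)$.

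The set $O_{m-1}$ is open and the boundary is nowhere dense in any domain. We therefore obtain
\[
 Z_m\cap\mathcal N=b^{-1}(\Delta\backslash B^\pg).
\]
So within $\mathcal N$, the set $Z_m$ is a domain and $u$ is an isomorphism onto $Z_m\cap S$. Both properties are local, and are preserved by pull-back and by the finite quotients that change the level. By Hecke translation they hold everywhere.

A compact subset of $Z_m$ is covered by finitely many translates of sets $\mathcal N$, and on each of them $h$ has a positive lower bound. Conversely, a single power of $\lambda(r)$ moves $\{h\geq\varepsilon\}\subset Y_\Phi$ into a set $\{h\geq t'\}$ with $t'$ as large as we please, and this set is relatively compact in $Z_m\cap\mathcal N$.
\end{proof}

\subsection{Existence of the locus}
The set $V$ is a compact Hecke stable subset of $S$. Let $x\in V$ be classical. Some cocharacter degenerates $\rho_x$ to a representation with reductive Zariski closure \cite{BT}. By Lemmas \ref{lem:ss} and \ref{lem:deg}, $x$ is $\ell$-good for every $\ell$. By Lemma \ref{lem:bad}, a classical point outside $V$ is $\ell$-good for no $\ell$. It remains to prove that $V$ is a domain.

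Assume that $K=K_rK^r$, where $K_r$ is pro-$r$ and acts trivially modulo $r^2$ on a lattice in $\fg_{\Q_r}$. Write $N(x)$ for the $r$-adic monodromy operator of a classical point, and $|N(x)|$ for its $r$-adic operator norm. Inertia acts unipotently, so $|N(x)|\leq e(x)$.

The canonical bundle of $S$ extends to an ample Hecke equivariant line bundle $\omega$ on $\Smin$ \cite[Chapter 8]{Pi1}. Choose a continuous metric on it, and finitely many sections $s_i$ of a power of $\omega$ whose common zero set is the boundary. Put $\delta=\min_i(-\log\|s_i\|)$. The $s_i$ vanish on the boundary of each of the finitely many compact charts $M_{\sigma_{\geq t}}|_{B^\pg}$. So $\delta\geq c_0h-c_2$ on every $Y_\Phi$, with constants $c_0>0$ and $c_2$. An element of $C\cap r^j\Lambda$ has $h\geq r^j$. Thus \eqref{eq:den} and Lemma \ref{lem:bad} give $c_1>0$ such that
\begin{equation}\label{eq:Liou}
 \delta(x)\geq\frac{c_1}{e(x)\,|N(x)|}-c_2\qquad\text{for all classical }x\in S\setminus V.
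\end{equation}

\begin{lem}\label{lem:escape}
Let $f\colon\mathcal W\to S$ be a morphism from a smooth affinoid, with a reduction of the pulled-back $K_r$-torsor to a closed subgroup $H$. Assume that $H$ normalizes a subspace $\mathfrak n\subset\fg_{\Q_r}$ spanned by commuting nilpotent elements, and that $N(x)\in\mathfrak n\setminus\{0\}$ for all classical $x\in\mathcal W$. Then $f(\mathcal W)\cap V=\varnothing$.
\end{lem}

\begin{proof}
By \cite{BT}, there is a parabolic subgroup of $G_{\Q_r}$ containing $H$ whose nilradical contains $\mathfrak n$. Let $g=\mu(r)$ for a cocharacter $\mu$ defining it, so that $\mathrm{Ad}(g^{-1})$ contracts the nilradical. Passing to an \'etale cover, we may assume that $f^*\omega$ is trivial and $g^{-j}Hg^j\subset K_r$ for all $j\geq0$.

Translation by $g^j$ then defines morphisms $f_j\colon\mathcal W\to S$ and isomorphisms $f_j^*\omega\cong f^*\omega$. Each pair $(f_j,f_{j+1})$ factors through the Hecke correspondence of $g$. Hence these isomorphisms change logarithms of norms by $O(j)$.

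By the reduced fiber theorem, there is $e$ such that every function on $\mathcal W$ attains its maximum at a classical point with $e(x)\leq e$. At such points $0<|N(f_jx)|=O(r^{-j})$ uniformly. Applying this to the functions $f_j^*s_i$ and using \eqref{eq:Liou}, we find $\delta\circ f_j\geq c_3r^j-O(j)$ on all of $\mathcal W$, with $c_3>0$. But $V$ is Hecke stable and $\delta$ is bounded on $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
Choose a compact domain containing $V$. By \cite[Theorem 1.4]{Ha}, after extending $F$ it has an \'etale cover by the generic fibers of finitely many affine strictly semistable formal schemes $\mathfrak X$. We may assume that on each of them a uniformizer is a product $z_0\cdots z_k$ of \'etale coordinates. It suffices to prove that the inverse image of $V$ in each generic fiber is a compact domain.

Let $\mathfrak S$ be a connected stratum of the special fiber, on which exactly the $z_i$ with $i\in I$ vanish. Its \emph{star} is the open union of the strata whose closures contain it. The $K_r$-torsor is tamely ramified. By Abhyankar's lemma \cite{GM}, on the tube of $\mathfrak S$ it reduces to a group $H$ containing commuting inertia elements $\gamma_i$ ($i\in I$), each topologically generating a normal subgroup. They are unipotent on $\fg$, since Frobenius conjugates each to a proper power of itself and $K_r$ is small. Put $N_i=\log\gamma_i$. For a classical point $x$ in the tube of the star, $N(x)$ is conjugate to
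\[
 \sum_{i\in I}\ord(z_i(x))N_i,
\]
and the conjugation is by $H$ if $x$ lies in the tube of $\mathfrak S$.

Let $V_{\mathfrak S}$ be the part of the tube of the star where $(\ord z_i)_{i\in I}$ lies in the real span of the $\Q$-linear relations among the $N_i$. It is a compact domain. Its classical points are $r$-good, so it maps into $V$. Any point of the tube of $\mathfrak S$ outside $V_{\mathfrak S}$ lies in an affinoid to which Lemma \ref{lem:escape} applies, with $\mathfrak n$ the span of the $N_i$. Hence the inverse image of $V$ is the finite union $\bigcup_{\mathfrak S}V_{\mathfrak S}$. We may therefore take $S^\pg=V$, and Proposition \ref{prop:part} completes the induction.
\end{proof}

\section{Comparison of cohomology}\label{sec:coh}
\subsection{Motivic theories}
For a sheaf of complexes $\cH$ and a cusp $\Phi$, put
\[
 \mathcal E_\Phi=\varinjlim_{t\to0}\fib\bigl(\cH(Y_\Phi)\to\cH(Y_\Phi\cap\{h<t\})\bigr).
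\]

\begin{prop}\label{prop:dev}
Let $\cH$ be a motivic theory or $R\Gamma((-)_{\Cp},\F_p)$. The fiber of $\cH(S)\to\cH(S^\pg)$ has a finite filtration with graded pieces $\bigoplus_{\dim B=m}\mathcal E_\Phi$, for $0\leq m<d$.
\end{prop}

\begin{proof}
Consider the sheaf $\mathcal G(O)=\cH(O\cap S)$ on the compact Hausdorff space $\Smin$. Apply Lemma \ref{lem:oc} on $S^\Sigma$. It shows that the restriction of $\mathcal G$ to a domain is given by the same formula, since the two sheaves agree on compact domains. The fiber in question is thus $R\Gamma_c(O_{d-1},\mathcal G)$. It is filtered with graded pieces $R\Gamma_c(Z_m,\mathcal G)$, and Theorem \ref{thm:geom} (iii) identifies these with the stated sums.
\end{proof}

\begin{thm}\label{thm:motive}
For every motivic theory $\cH$, the map $\cH(S)\to\cH(S^\pg)$ is an isomorphism.
\end{thm}

\begin{proof}
The open set $\{w\in C\mid h(w)<t\}$ is homeomorphic to $C$ by radial scaling, so both are contractible. By Lemmas \ref{lem:convex} and \ref{lem:triv}, the map $\cH(\Omega)\to\cH(\Omega\cap\{h<t\})$ is an isomorphism. Taking derived $\Delta$-invariants gives $\mathcal E_\Phi=0$. Now use Proposition \ref{prop:dev}.
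\end{proof}

\begin{cor}\label{cor:real}
The inclusion $S^\pg\subset S$ induces isomorphisms of Berkovich motives, of overconvergent de Rham cohomology and of Hyodo--Kato cohomology. For $\ell\ne p$, the map \eqref{eq:IM} is bijective for all automorphic $\ell$-torsion or $\ell$-adic coefficients.
\end{cor}

\begin{proof}
The first two cases were explained in Section \ref{sec:rig}. The de Rham cohomology of $S$ is that of the algebraic variety by \cite{Kie}. The Hyodo--Kato case follows from the de Rham case over $\Cp$ by the functorial Hyodo--Kato isomorphism \cite{CN}.

Apply the theorem to $R\Gamma((-)_{\Cp},\Z/\ell^n)$ at all levels. The Hochschild--Serre spectral sequence gives the comparison for finite automorphic coefficients. Poincar\'e duality \cite[\S7.5]{Hu1} turns it into \eqref{eq:IM}, and \cite[Theorem 3.1]{Hu2} allows passage to $\ell$-adic coefficients.
\end{proof}

All these maps come from the inclusion, so they commute with Hecke correspondences, and with Galois, Frobenius and monodromy operators where these act.

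\subsection{$p$-torsion coefficients}\label{subsec:modp}
\begin{thm}\label{thm:modp}
Let $\cL$ be an automorphic local system of finite abelian $p$-groups. The fiber of $R\Gamma(S_{\Cp},\cL)\to R\Gamma(S^\pg_{\Cp},\cL)$ has no cohomology in degrees $\leq c$.
\end{thm}

\begin{proof}
By the Hochschild--Serre spectral sequence we may assume $\cL=\F_p$. Fix a cusp, put $d_T=\dim T$ and $d_A=\dim(A/B)$, and set $c_\Phi=d_T+d_A=d-\dim B\geq c$. By Proposition \ref{prop:dev}, it suffices to show that $\mathcal E_\Phi$ lies in degrees $>c_\Phi$. We work over $\Cp$.

\smallskip
\emph{Step 1: reduction to a fiber.}
By Hochschild--Serre again, it is enough that every class of degree $\leq c_\Phi$, at any level, dies at a deeper level. At a standard level, the powers of $\varphi=\varphi_p\colon Y_\Phi\to Y_\Phi$ are isomorphic to maps changing the level. So it suffices to treat $\varinjlim_\varphi\mathcal E_\Phi$. The same spectral sequence lets us replace $\Delta$ by the kernel of its action on $B$.

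Refine the fan so that $h$ is linear on each cone. Put $\overline Y=\Delta\backslash\overline M(B^\pg,0)$, and let $j\colon Y_\Phi\to\overline Y$ be the inclusion. The map $h\colon\overline Y\to(0,\infty]$ is proper. Hence $\mathcal E_\Phi=R\Gamma_c(\overline Y,Rj_*\F_p)$, with compact supports in Berkovich's sense. The map $\varphi$ raises the toric coordinates to the power $p^2$, so it kills $R^ij_*\F_p$ for $i>0$. Therefore
\[
 \varinjlim_\varphi\mathcal E_\Phi=\varinjlim_\varphi R\Gamma_c(\overline Y,\F_p).
\]
By the Leray spectral sequence and base change \cite[Theorem 5.3.1]{Be}, we may replace $B^\pg$ by a geometric point, with complete algebraically closed field $k$. By Lemma \ref{lem:triv}, $A$ extends to an abelian scheme $\mathcal A$ over $\mathcal O_k$, and $\val$ is defined by the symmetric extensions $\cL_\beta$ of the $L_\beta$. It suffices to show, for each rational $t>0$, that
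\[
 \mathcal E_t=\varinjlim_nR\Gamma_c\bigl(\varphi^{-n}\{h>t\},\F_p\bigr)
\]
lies in degrees $>c_\Phi$.

\smallskip
\emph{Step 2: tilting.}
Decompose $\{w\in C\mid h(w)\geq t\}$ into the \emph{cells} $\sigma_{\geq t}$ and $\sigma\cap\{h=t\}$, for interior cones $\sigma$. The group $\Delta$ permutes the cells freely, with finitely many orbits. For a cell $\Pi$ and $\beta\in\Lambda^\vee[1/p]$ put
\[
 I_\Pi(\beta)=\{a\in k\mid\ord(a)+\beta\geq0\text{ on }\Pi\},\qquad
 \cL_{\beta,\infty}=\varinjlim_n\,[p^n]_*\cL_{p^{2n}\beta}.
\]
Over an affine open subset of the formal completion of $\mathcal A$, the space $M_\Pi$ is affinoid. The limit of its inverse images under the $\varphi^n$ is described by the $p$-complete algebra
\[
 R_\Pi=\widehat{\bigoplus}_\beta\ \cL_{\beta,\infty}\otimes_{\mathcal O_k}I_\Pi(\beta).
\]
This algebra is perfectoid. For its part of weight $0$ this is the known statement for $\varprojlim_{[p]}\mathcal A$, which holds because $[p]$ factors through Frobenius modulo $p$ (see the appendix of \cite{PS}). The part of weight $\beta$ is zero or invertible over the part of weight $0$, and its $p$-th tensor power is the part of weight $p\beta$. So Frobenius is an isomorphism $R_\Pi/p^{1/p}\to R_\Pi/p$.

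The tilt $R_\Pi^\flat$ is again a completed sum over $\beta$, and $R_\Pi^\flat/\varpi=R_\Pi/p$ for $\varpi=p^\flat$. Its Frobenius $\Fr$ is bijective and multiplies weights by $p$. Let $\mathcal C$ be the total complex formed by placing $R\Gamma_{\mathrm{Zar}}(\mathcal A/p,R_\Pi^\flat)$ in degree $\operatorname{codim}\Pi$, for $\Pi$ modulo $\Delta$, with signed restrictions to faces as differentials.

The star of an interior cone is a complete fan in the quotient space. So this cellular complex is the Mayer--Vietoris complex for the pair $(\{h\geq t\},\{h=t\})$ in $\overline Y$. Tilting and passage to the limit \cite[\S7]{Sc1}, followed by the Artin--Schreier sequence, give
\begin{equation}\label{eq:AS}
 \mathcal E_t=\fib\bigl(\Fr-1\colon\mathcal C[1/\varpi]\to\mathcal C[1/\varpi]\bigr).
\end{equation}
Since $\Delta$ permutes the cells freely, $\mathcal C/\varpi$ is the complex of derived $\Delta$-coinvariants of
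\begin{equation}\label{eq:modp}
 \bigoplus_\beta R\Gamma(\mathcal A/p,\cL_{\beta,\infty}/p)\otimes_{\mathcal O_k}J_\beta,
 \qquad J_\beta^i=\bigoplus_{\operatorname{codim}\Pi=i}I_\Pi(\beta).
\end{equation}

\smallskip
\emph{Step 3: the complex $J_\beta$.}
Call $\beta$ \emph{negative} if $-\beta$ is positive. We claim that $J_\beta$ is acyclic unless $\beta$ is negative, and that it is then quasi-isomorphic to a free module of rank one in degree $d_T$.

For $s\in\Q$, let $D_s$ be the cellular chain complex spanned by the cells on which $\beta\geq s$, and put $\mathfrak a_s=\{a\in k\mid\ord a\geq-s\}$. Then $J_\beta=\sum_s\mathfrak a_s\otimes D_s$.

In $U(\R)\times\R$, take the closed cones over the sets $\Pi\times\{1\}$, together with all the cones $\sigma\times\{0\}$. They form a fan with convex support $\{(w,z)\mid w\in C^*,\ 0\leq tz\leq h(w)\}$. The cones $\sigma\times\{0\}$ form a subfan with convex support $C^*$. After projectivizing, $D_s$ is the relative chain complex of the two subcomplexes made of the polytopes on which $\beta(w)-sz\geq0$.

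Each subcomplex is a deformation retract of the part of the corresponding support where $\beta(w)-sz\geq0$. Indeed, in each remaining polytope, in order of decreasing dimension, one projects away from an interior point where this form is negative. These parts are convex, so they are empty or contractible; the linear contraction is continuous by the finiteness property in (d). The second is empty exactly when $\beta$ is negative.

Thus $D_s$ is acyclic if $\beta$ is not negative. If $\beta$ is negative, let $s_0$ be its maximum on $\{h\geq t\}$. Then $D_s=0$ for $s>s_0$, while for $s\leq s_0$ the complex $D_s$ has the homology of a point. For $s_1>\dots>s_n$, the complex $\sum_i\mathfrak a_{s_i}\otimes D_{s_i}$ has a filtration with quotients $\mathfrak a_{s_1}\otimes D_{s_1}$ and $\mathfrak a_{s_i}\otimes(D_{s_i}/D_{s_{i-1}})$. Passing to the union proves the claim, the free module being $\mathfrak a_{s_0}$.

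\smallskip
\emph{Step 4: Frobenius.}
For negative $\beta$, the bundles $\cL_{p^{2n}\beta}$ are anti-ample. By Mumford's vanishing theorem their cohomology lies in degree $d_A$. The group $\Delta$ acts freely on the negative $\beta$, since it is torsion-free and acts properly on the open dual cone. By \eqref{eq:modp} and Step 3, $\mathcal C/\varpi$ is concentrated in degree $c_\Phi$.

The complex $\mathcal C$ is derived $\varpi$-complete. Hence it too is concentrated in degree $c_\Phi$, and $H=H^{c_\Phi}(\mathcal C)$ is torsion-free and complete. It is a completed direct sum of modules $H_{[\beta]}$, indexed by the $\Delta$-orbits of negative $\beta$. Give $H[1/\varpi]$ the norm defined by $H$. As $\Fr$ is bijective on $H$, we have $\|\Fr x\|=\|x\|^p$.

Suppose $\Fr x=x$. Then $\|x_{[\beta/p^n]}\|=\|x_{[\beta]}\|^{1/p^n}$ for all $n$. The orbits $[\beta/p^n]$ are distinct, so the left side tends to $0$. Hence every $x_{[\beta]}$ vanishes. So $\Fr-1$ is injective on $H[1/\varpi]$, and by \eqref{eq:AS} the complex $\mathcal E_t$ is concentrated in degree $c_\Phi+1$.
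\end{proof}

\section{Examples}\label{sec:ex}
The following two examples complete the proof of Theorem \ref{thm:C}.

\begin{exa}
Let $(G,X)$ be as in Section \ref{subsec:red}, with adjoint group that of a unitary group of signature $(d,1)$ for an imaginary quadratic field. The boundary of $\Smin$ is finite and non-empty, so $c=d$. Take $K$ standard for one cusp. We show that $H^d(S^\pg_{\Cp},\F_p)$ is infinite, for every $p$.

Here $T=\mathbb G_m$ and $\Delta=1$. We use the notation of Section \ref{subsec:modp}, with $\beta=-1$. The cokernel $\mathcal Q$ of $\mathcal O_{\mathcal A}\to[p]_*\mathcal O_{\mathcal A}$ is locally free. By Serre duality and Serre vanishing, $H^{d_A-1}(\mathcal A/p,\mathcal Q\otimes\cL_{p^{2n}\beta})=0$ for large $n$. So the transition maps defining $H^{d_A}(\cL_{\beta,\infty}/p)$ are eventually injective, and $H_\beta\neq0$.

The space $H_\beta[1/\varpi]$ does not depend on $t$, and by Step 3 its norm is $p^t$ times a fixed norm. Choose $x$ in it with norm at least $1$ for all $t>0$. Suppose that $\zeta x=\Fr y-y$ with $\zeta\in\overline\F_p^\times$. As in Step 4, $y_{\beta/p^n}=0$ for $n\geq1$. Then $y_{p^n\beta}=-\Fr^n(\zeta x)$ for $n\geq0$, which does not tend to $0$. This is impossible.

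So the elements $\zeta x$ give distinct classes in $\varinjlim_\varphi H^{d+1}(\mathcal E_\Phi)$. They form one orbit under the roots of unity in $T$ of order prime to $p$. Hence $H^{d+1}(\mathcal E_\Phi)$ itself contains an infinite orbit. The filtration in Proposition \ref{prop:dev} has a single step, and $H^*(S_{\Cp},\F_p)$ is finite. Therefore the restriction map has infinite cokernel in degree $d$.
\end{exa}

\begin{exa}
Let $p=3$ and $S=Y(11)\times Y(11)$, so that $c=1$. Each component of $X(11)$ has good reduction and dominates the elliptic curve $X_1(11)$, which is ordinary at $3$. Hence there is a non-zero class $a\in H^1(Y(11)_{\Cp},\F_p)$ coming from an \'etale cover of the smooth proper model.

By the K\"unneth formula, $a\boxtimes a\neq0$ in $H^2(S_{\Cp},\F_p)$. Its restriction to $S^\pg_{\Cp}$ is pulled back from the special fiber of $Y(11)\times Y(11)$. This is an affine scheme of characteristic $p$, so its $H^2$ with coefficients in $\F_p$ vanishes. Thus restriction is not injective in degree $c+1$.
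\end{exa}

\end{document}
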